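\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sW}{\mathsf W}
\newcommand{\sS}{\mathsf S}
\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\pot}{\operatorname{pot}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
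\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Equilibria with prescribed boundary]{Counterexamples to Grad's conjecture\\ on open sets of domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sufficiently thin tube around an arbitrary smooth embedded closed curve in $\R^3$, and every domain close enough to such a tube, carries a smooth magnetohydrostatic equilibrium whose field vanishes nowhere and whose pressure levels are nested tori. Counterexamples to Grad's conjecture therefore exist on an open set of domains of every knot type, whereas earlier constructions produce the boundary together with the solution. The pressure and the rotational transform can be prescribed as functions of the flux, and in each finite regularity class the transform may have shear. We also prove that a stable equilibrium survives all deformations of its boundary only if its transform is Diophantine on the boundary, and that it survives them in $C^\infty$ only if the shear vanishes there.
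\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the magnetohydrostatic (MHS) equations
\begin{equation}\label{eq:mhs}
 B\times\curl B+\nabla P=0,\qquad \diver B=0\quad\text{in }\Omega,
 \qquad B\cdot n=0\quad\text{on }\pa\Omega,
\end{equation}
on a solid torus $\Omega\subset\R^3$ that is given in advance. The unknowns are the magnetic field $B$ and the pressure $P$ of a plasma at rest. For confinement, the levels of $P$ should be nested tori which start at $\pa\Omega$ and shrink to a closed curve, the \emph{magnetic axis}. Grad expected that, without symmetry, such solutions do not form a general class \cite{Grad67} and do not even occur in smooth families \cite{Grad85}; see \cite{CDG} for a precise formulation. The second assertion was disproved by G\'omez-Serrano, Liehr and Taylor \cite{GLT}. We address the first one, by solving \eqref{eq:mhs} for every $\Omega$ in an open set of domains.

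\subsection{Equilibria with prescribed profiles}

Let $\T=\R/2\pi\Z$ and
\[
 Q=Q_\eps=\{(x,\zeta)\in\R^2\times\T:|x|\le\eps\},\qquad
 \psi=\tfrac12|x|^2,\qquad \psi_e=\tfrac12\eps^2,
\]
and let $\theta$ be the polar angle of $x$. Given smooth functions $p(\psi)$ and $\iota(\psi)$, we put $Z=\pa_\zeta+\iota(\psi)\pa_\theta$. An \emph{equilibrium of class $C^r$ on $\Omega$ with profiles $(p,\iota)$} is an orientation-preserving $C^{r+1}$ diffeomorphism $X:Q\to\Omega$ for which
\begin{equation}\label{eq:BP}
 B\circ X=J^{-1}ZX,\qquad P\circ X=p(\psi),\qquad J=\det\nabla X,
\end{equation}
solve \eqref{eq:mhs}. The field $B$ has no zeros, $2\pi\psi$ is its toroidal flux, $\iota$ is its \emph{rotational transform}, and $\iota'$ is the \emph{shear}. If $p'\ne0$ on $[0,\psi_e]$, the pressure levels are nested tori around the nondegenerate axis $X(0,\T)$. Finding $X$ from $\Omega$, $p$ and $\iota$ is the fixed-boundary problem which goes back to Kruskal and Kulsrud \cite{KK}, and which stellarator codes treat numerically \cite{HW}.

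\subsection{Historical comments}

On prescribed nonsymmetric domains, equilibria with nonconstant pressure were obtained by Bruno and Laurence \cite{BL} and by Enciso, Luque and Peralta-Salas \cite{ELP}. Their pressure is piecewise constant and their fields have current sheets. The smooth solutions of Lortz \cite{Lortz} need a plane of symmetry.

The main theorem of \cite{GLT} provides, for each large $N$, a one-parameter family of smooth solutions with nested pressure tori and symmetry group $C_N$. The axis is a round circle on which $B$ vanishes, and the field lines are closed. Landreman \cite{Lan} then found explicit analytic families with nonvanishing field, one of them with shear. Explicit families without stellarator symmetry, and with any number of periods, followed in \cite{ICLT,IJLCT}, and de Lacy and Sato \cite{LS} constructed an analytic family with trivial symmetry group.

Closest to this article is the work of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They obtain smooth equilibria of any knot type with any nonzero constant slope, as well as equilibria with shear of any finite regularity, by deforming a multiply covered axisymmetric solution. Two ideas used below appear in their paper. The radial displacement is kept as an unknown next to the variation of the field, which gives a coercive problem without small divisors, and weak shear is handled by commutator estimates at finite regularity. They impose no boundary condition, and the domain, the representative of the knot and the pressure profile are outputs of their construction.

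In none of these smooth counterexamples can the boundary be chosen freely. Here we prescribe it within an open set, around an arbitrary curve, and we prescribe both profiles. The boundary condition brings back the small divisors, and we prove that it must.

\subsection{The main result}

Let $\gamma:\T\to\R^3$ be a smooth embedded curve, parametrized by arclength after a dilation. We take a positive orthonormal frame $(e_1,e_2,\gamma_\zeta)$ and rotate it by a periodic angle so that $\mathsf t=\pa_\zeta e_1\cdot e_2$ is constant. The angle $\theta$ will be measured in this framing. Writing $\gamma_{\zeta\zeta}\cdot(e_1-ie_2)=\sum_ng_ne^{in\zeta}$, we define
\begin{equation}\label{eq:D}
 \cD(\iota_0)=(\iota_0+\mathsf t)^2+\sum_{n\in\Z}|g_n|^2
 \Bigl(1-2\,\frac{\iota_0+\mathsf t}{\iota_0+n}\Bigr),\qquad \iota_0\notin\Z.
\end{equation}
A \emph{shape function} is a smooth function $\rho\ge0$ on $\R^3$, constant near infinity, which vanishes exactly on $\gamma$ and has nondegenerate normal Hessian there.

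\begin{theorem}[Equilibria with prescribed boundary]\label{thm:main}
Let $\gamma$ be as above, and let $p,\iota\in C^\infty(\R)$ satisfy $p'(0)\ne0$ and $\iota(0)\notin\mathbb Q$. There is a shape function $\rho$ such that, for all integers $r,\tau\ge2$, the following holds with some $l\in\mathbb N$ and $\eps_0>0$. Suppose that $0<\eps<\eps_0$ and $f\in C^\infty(\R^3)$ satisfy
\begin{equation}\label{eq:dio}
 |m\iota(\psi_e)+n|\ge\eps^\tau|m|^{-\tau}\quad(m,n\in\Z,\ m\neq0),
 \qquad \norm f_{C^l}\le\eps^l,
\end{equation}
and let $\Omega=\{\rho\le\psi_e+f\}$.
\begin{enumerate}
\item (Existence). There is an equilibrium $X:Q_\eps\to\Omega$ of class $C^r$ with profiles $(p,\iota)$. Its axis lies within $O(\eps^2)$ of $\gamma$.
\item (Smoothness). If $\iota$ is constant, the equilibrium is of class $C^\infty$.
\item (Round tubes). If $p'(0)\cD(\iota(0))>0$, and $|p'(0)|$ is below a positive threshold depending only on the framed curve and on $\iota(0)$, one can take $\rho=\frac12\operatorname{dist}(\cdot,\gamma)^2$ near $\gamma$. For every $\gamma$, the function $\cD$ is negative on some open interval.
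\item (Families). If $f$ depends smoothly on $t\in\T$ and its bound holds in $C^l(\R^3\times\T)$, then $X$ has the stated regularity jointly in $(x,\zeta,t)$.
\end{enumerate}
\end{theorem}

Every smooth domain sufficiently $C^l$-close to $\{\rho\le\psi_e\}$ has the above form. If $\iota$ is a Diophantine constant, the first condition in \eqref{eq:dio} holds for some $\tau$ and all small $\eps$. If $\iota'(0)\neq0$ and $\tau\ge3$, it holds on a set of $\eps$ of density one at $0$. Indeed, as $\eps$ doubles, $\iota(\psi_e)$ sweeps out an interval of length comparable to $\eps^2$, in which the excluded values have measure $O(\eps^\tau)$. In this case, rational surfaces are dense and the pressure gradient vanishes on none of them.

\begin{corollary}\label{cor:tubes}
Every sufficiently thin round tube around a smooth embedded closed curve has a $C^\infty$ neighborhood of domains, each of which carries a smooth equilibrium with $p'<0$ whose field lines are dense in the pressure tori. For every $N\ge1$, there is a smooth one-parameter family of such equilibria, on pairwise nonsimilar domains, whose group of Euclidean symmetries is exactly $C_N$, whether or not a reversal of $B$ is allowed.
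\end{corollary}

We next ask whether the arithmetic condition and the finite regularity are needed. We say that a smooth equilibrium $X$ \emph{persists in $C^r$} if every smooth function on $\pa\Omega$ is the normal velocity at $t=0$ of the boundaries of a family of equilibria $X_t$ with the same profiles, jointly of class $C^{r+1}$, with $X_0=X$. \emph{Stability} is a pointwise positivity condition, defined in Section~\ref{ss:stable} and satisfied by the solutions in Theorem~\ref{thm:main}. No thinness is assumed in the next statement.

\begin{theorem}[Persistence]\label{thm:sharp}
Let $X$ be a smooth stable equilibrium.
\begin{enumerate}
\item If $\iota$ is a Diophantine constant, then $X$ persists in $C^\infty$.
\item If $X$ persists in $C^2$, then $\iota(\psi_e)$ is Diophantine.
\item If $X$ persists in $C^\infty$, then $\iota'(\psi_e)=0$.
\end{enumerate}
\end{theorem}

For stable equilibria with weak shear, Grad's obstruction thus limits the regularity but does not prevent existence. Part (3) does not exclude smooth solutions with shear on special domains, such as those of \cite{Lan}. Whether every solid torus carries an equilibrium with nested pressure tori remains open.

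\subsection{Strategy of the proof}

The proof combines a linear estimate, a Nash--Moser iteration and an asymptotic expansion.

\textbf{The linearized problem.} Up to a small term, the linearized equation asks for $U$ in a fixed subspace $\cV$ such that $\cA U-F$ is orthogonal to $\cV$. Here, $\cA$ is a symmetric $4\times4$ matrix function. If $\cA$ is positive, this problem is solvable in $L^2$ for any $\iota$.

\textbf{The uniform inverse.} Angular derivatives preserve $\cV$ and its complement. Derivatives in $x$ preserve their orthogonality up to two errors. The interior error is small when the shear is weak. The boundary error contains the small divisors, and it makes one derivative in $x$ as costly as $\tau+1$ angular derivatives. With this grading, the inverse is tame.

\textbf{The Nash--Moser scheme and the thin tubes.} All constants are polynomial in $1/\eps$, so an approximate solution with error $O(\eps^\infty)$ can be corrected. We construct one and show that $\cA$ is positive when the magnetic well is deep enough.

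\subsection{Outline of the paper}

Sections~\ref{sec:eq} and~\ref{sec:spaces} set up the equations and the spaces. We invert the linearization in Section~\ref{sec:inverse} and run the iteration in Section~\ref{sec:NM}. Section~\ref{sec:tubes} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:tubes}, and Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

\section{Coordinates and equations}\label{sec:eq}

We give $Q$ its flat metric, which identifies vector fields with one-forms, and its volume form $\vol=d\psi\wedge d\theta\wedge d\zeta$. Thus, $\nabla\psi=x$. We write $D=(\pa_1,\pa_2)$, $D^\perp=(-\pa_2,\pa_1)$, $\Delta=\pa_1^2+\pa_2^2$ and $\rot w=\pa_1w_2-\pa_2w_1$. A prime denotes $d/d\psi$, and $L_\xi$ is the Lie derivative. A field is \emph{invariant} if it is fixed by the translations in $\theta$ and $\zeta$, and $\Pi$ is the average over these translations.

\subsection{The nonlinear map}

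Let $\beta=i_Z\vol=d\psi\wedge(d\theta-\iota\,d\zeta)$ and $M=J^{-1}(\nabla X)^T\nabla X$. Since $d\beta=0$ and $Z\psi=0$, the field \eqref{eq:BP} is solenoidal and tangent to the boundary. Its dual one-form $B^\flat$ pulls back to $MZ$. Force balance, $i_BdB^\flat=dP$, therefore says that $(w,q)=(MZ,-p'J)$ solves the linear equation
\begin{equation}\label{eq:N}
 i_Zdw+q\,d\psi=0.
\end{equation}
For functions $\phi,\mu$ and an invariant one-form $\omega$, we put $I=\omega(\pa_\theta)$, $G=\omega(\pa_\zeta)$ and
\begin{equation}\label{eq:W}
 \sW(\phi,\mu,\omega)=\bigl(d\phi+\mu\,d\psi+\omega,\ G'+\iota I'-Z\mu\bigr).
\end{equation}
This is the covariant representation of Boozer \cite{Boozer}. It solves \eqref{eq:N} because $d\omega=d\psi\wedge(I'd\theta+G'd\zeta)$. Given a defining function $\varrho$ of the boundary, we seek zeros $Y=(X,\phi,\mu,\omega)$ of the map $\cF=(\cF_1,\cF_2,\cF_\pa)$,
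\[
 (\cF_1,\cF_2)=(MZ,-p'J)-\sW(\phi,\mu,\omega),\qquad \cF_\pa=\varrho\circ X|_{\pa Q}.
\]

\subsection{The linearization}

For a vector field $\xi$ on $Q$, we set
\[
 U(\xi)=(v,u),\qquad v=[\xi,Z]+(\diver\xi)Z,\qquad u=x\cdot\xi.
\]
Then $i_v\vol=L_\xi\beta=d(i_\xi\beta)$, and
\begin{equation}\label{eq:constraint}
 \diver v=0,\qquad x\cdot v+Zu=0.
\end{equation}
To $Y$ we associate the number $\sigma=I'(0)$ and
\begin{gather*}
 \eta=-d\mu+(I'-\sigma)\,d\theta+(G'+\sigma\iota)\,d\zeta,\qquad
 K=-(p''J+G''+\iota I''+\sigma\iota'),\\
 \cA=\begin{pmatrix}M&-\eta\\-\eta^T&K\end{pmatrix}.
\end{gather*}
The choice of $\sigma$ makes $\eta$ smooth on the axis.

\begin{lemma}\label{lem:lin}
Let $(w,q)=\sW(\phi,\mu,\omega)$. The derivative of $(MZ,-p'J)$ in the direction $\dot X=(\nabla X)\xi$ is
\[
 -\cA U(\xi)+\sigma(i_\xi\beta,0)+\sW\bigl(w(\xi),-\eta(\xi),0\bigr)
 +\bigl(L_\xi\cF_1,\diver(\cF_2\xi)\bigr).
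\]
Off the axis, this also holds with $\sigma$ replaced by $0$ throughout.
\end{lemma}

\begin{proof}
We have $dw=\sigma\beta+d\psi\wedge\eta$ and $q=\eta(Z)$. The form $MZ$ is the Hodge star of $\beta$ in the metric induced by $X$, and the variation of this metric is its Lie derivative along $\xi$. The variation of $MZ$ is therefore $L_\xi(MZ)-Mv$. We insert $MZ=w+\cF_1$ and
\[
 L_\xi w=d(w(\xi))+\sigma\,i_\xi\beta+u\eta-\eta(\xi)\,d\psi
\]
to obtain the first component. The variation of $J$ is $\diver(J\xi)$, so that of $-p'J$ is $\diver((q+\cF_2)\xi)+p''Ju$. Finally,
\[
 \diver(q\xi)=Z(\eta(\xi))+\eta(v)+d\eta(\xi,Z),\qquad
 d\eta(\xi,Z)=(G''+\iota I''+\sigma\iota')u.
\]
The value of $\sigma$ played no role in this computation.
\end{proof}

\subsection{Stability}\label{ss:stable}

We express $i_\xi\beta$ through $v$, modulo closed forms. On each disk $\zeta=\text{const}$, we write $v^\zeta=\Delta h_0$ and $(v^1,v^2)=Dh_1-D^\perp h_2$, where $h_0,h_1$ vanish on the boundary and $h_2$ has mean zero, and we set $\pot v=(D^\perp h_0,h_2)$. If $\diver v=0$, then $h_1=-\pa_\zeta h_0$ and $\curl\pot v=v$. In particular, $i_\xi\beta-\pot v$ is closed. The operator $\pot$ commutes with the angular translations and gains one derivative in $x$. The first nonzero Dirichlet and Neumann eigenvalues of the unit disk exceed one, so $\norm{\pot v}\le\eps\norm v$, where $\norm\cdot$ is the norm of $L^2(Q)$. We define
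\[
 \cL U=\cA U-\sigma(\pot v,0).
\]

We call $Y$ \emph{stable} if $\cA>\eps|\sigma|$ as a quadratic form at each point of $Q$. Then $\cL$ is coercive on $L^2$. An equilibrium is stable if it is the first entry of a stable $Y$ with $\cF_1=\cF_2=0$. This is a sufficient condition, of the type considered in \cite{Sol,LRS}, for positivity of the energy of \cite{BFKK}.

\section{Function spaces and constraints}\label{sec:spaces}

In Sections~\ref{sec:spaces}--\ref{sec:NM}, we fix $r,\tau\ge2$ and $c_0\in(0,1)$, and we put $\nu=\tau+1$. We consider smooth $p,\iota,\varrho$ and a smooth $Y^0=(X^0,\phi^0,\mu^0,\omega^0)$ which satisfy the following for some $\Lambda\ge2$ and $l\in\mathbb N$.
\begin{itemize}
\item[(H1)] We have $\Lambda^{-1}\le\eps\le\Lambda$, and the $C^l$ norms of $p,\iota,\varrho,Y^0$ are at most $\Lambda$. Moreover, $\det\nabla X^0\ge\Lambda^{-1}$ on $Q$ and $\pa_\psi(\varrho\circ X^0)\ge\Lambda^{-1}$ on $\pa Q$.
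\item[(H2)] At $Y^0$, we have $\eps|\sigma|+2c_0\le\cA\le(2c_0)^{-1}$.
\item[(H3)] On $Q$, we have $|D\iota|\le1/l$, and $|m\iota+n|\ge\Lambda^{-1}$ for $0<|m|\le l$. Moreover, $|m\iota(\psi_e)+n|\ge\Lambda^{-1}|m|^{-\tau}$ for all $m\neq0$.
\end{itemize}
We write $A\lesssim A'$ for $A\le\Lambda^CA'$, where $C$ depends only on $r,\tau,c_0$ and the regularity indices involved. Finitely many indices are needed for the iteration, and $l$ is chosen last, large enough for all of them. When $\iota$ is constant, the estimates hold at all higher indices too, with constants that may depend on the data.

\subsection{A fixed scale of spaces}

A tensor field has \emph{mode} $\bk=(m,n)$ if $L_{\pa_\theta}$ and $L_{\pa_\zeta}$ multiply it by $im$ and $in$. The tensor $D^sf$ of all derivatives of order $s$ in $x$ has the same mode as $f$. We let $\jap T$ multiply the mode $\bk$ by $\jap\bk=(1+|\bk|^2)^{1/2}$. For integers $s\ge0$, we set
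\[
 \norm f_s=\norm{D^sf}+\norm{\jap T^{\nu s}f},\qquad [f]_s=\sum_{j\le s}\norm{D^jf},
\]
and we let $\cH^s$ be the completion of the smooth fields under $\norm\cdot_s$. On $\pa Q$, the symbol $\norm\cdot_s$ denotes the norm of $H^{\nu s}(\T^2)$. Rescaling the interpolation and trace inequalities on the unit disk gives, for $j<s$ and $\lambda\ge\Lambda$,
\begin{equation}\label{eq:interp}
 \norm{D^jf}+\lambda^{-1/2}\norm{D^jf}_{L^2(\pa Q)}\le C_s\lambda^{j-s}|f|_\lambda,
 \qquad |f|_\lambda:=\norm{D^sf}+\lambda^s\norm f.
\end{equation}
With $\lambda=\Lambda\jap\bk^\nu$ on each mode, this bounds the mixed derivatives. Hence, $\norm f_{H^s}\lesssim\norm f_s\lesssim\norm f_{H^{\nu s}}$, and differentiation and restriction to $\pa Q$ cost at most one unit of $s$.

The two parts of $\norm\cdot_s$ are Sobolev norms on the disks $\zeta=\text{const}$ and on the tori $\psi=\text{const}$. Moser's inequalities \cite{Moser}, applied on each disk and each torus, give
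\begin{equation}\label{eq:moser}
 \norm{fg}_s\lesssim\norm f_{L^\infty}\norm g_s+\norm f_s\norm g_{L^\infty},\qquad
 \norm{\Phi(f)}_s\lesssim1+\norm f_s.
\end{equation}
The second bound assumes that $f$, and the derivatives of $\Phi$ up to order $\nu s$ on its range, are $\lesssim1$.

To smooth a field, we extend it to $\R^2\times\T$ by a Sobolev extension operator in $x$ that commutes with rotations, cut off the commuting operators $|D|$ and $\jap T^\nu$ at height $\lambda\ge1$, and restrict to $Q$. The resulting operators $\sS_\lambda$ commute with the angular translations and satisfy
\begin{equation}\label{eq:smooth}
 \norm{\sS_\lambda f}_{s'}\lesssim\lambda^{s'-s}\norm f_s,\qquad
 \norm{f-\sS_\lambda f}_s\lesssim\lambda^{s-s'}\norm f_{s'},\qquad s\le s'.
\end{equation}
The usual convexity inequalities for the norms follow. Finally, for invariant functions,
\begin{equation}\label{eq:hardy}
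 f'=\mathsf H\Delta f,\qquad \frac{f-f(0)}\psi=2\mathsf Hf',\qquad
 \text{where }\ \mathsf Hf(x)=\int_0^1tf(tx)\,dt,
\end{equation}
and $\mathsf H$ is bounded on each $\cH^s$. The operations on $I$ and $G$ in Section~\ref{sec:eq} thus lose a fixed number of derivatives.

\subsection{The constraints}

We regularize \eqref{eq:constraint} with a parameter $0<\delta\le1$, on which no estimate will depend. For $\bk\ne0$, we put $\kappa=\delta+i(m\iota+n)$ and define two spaces of smooth pairs of mode $\bk$,
\begin{align*}
 \cV_\bk&=\{(v,u):\ \diver v=0,\ x\cdot v+\kappa u=0,\ u|_{\pa Q}=0\},\\
 \cW_\bk&=\{(\nabla\phi+\mu x,\bar\kappa\mu):\ \phi,\mu\text{ smooth of mode }\bk\}.
\end{align*}
For the zero mode, we set
\begin{align*}
 \cV_0&=\{((\iota u)'\pa_\theta+u'\pa_\zeta,u):\ u\in C^\infty[0,\psi_e],\ u(0)=u(\psi_e)=0\},\\
 \cW_0&=\{\sW(0,0,\omega):\ \omega\text{ smooth and invariant}\}.
\end{align*}
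We let $\cV^s$ and $\cW^s$ be the closed spans in $\cH^s$ of the $\cV_\bk$ and of the $\cW_\bk$.

\begin{lemma}\label{lem:split}
The spaces $\cV_\bk$ and $\cW_\bk$ are orthogonal in $L^2$, and their sum contains every smooth pair of mode $\bk$.
\end{lemma}

\begin{proof}
For $\bk\ne0$, we have $x\cdot v=0$ on $\pa Q$, so the inner product is $\int(x\cdot v+\kappa u)\bar\mu=0$. For $\bk=0$ and real fields, it is a multiple of $\int_0^{\psi_e}(u(G+\iota I))'d\psi=0$.

Let $F=(F_1,F_2)$ have mode $\bk\neq0$, and put $(v,u)=F-(\nabla\phi+\mu x,\bar\kappa\mu)$. The relation $x\cdot v+\kappa u=0$ holds if
\[
 \mu=\frac{x\cdot F_1+\kappa F_2-x\cdot\nabla\phi}{|x|^2+|\kappa|^2}.
\]
The conditions $\diver v=0$ and $x\cdot v|_{\pa Q}=0$ then form a conormal problem for $\phi$, with the smooth, invariant, positive definite matrix $\mathrm{Id}-x\otimes x/(|x|^2+|\kappa|^2)$. It has a smooth solution of mode $\bk$, and $u|_{\pa Q}=0$ because $\kappa\ne0$.

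For $\bk=0$ and $U\in\cV_0$, the condition $F-U\in\cW_0$ reads
\[
 u-u''-\iota\,(2\psi(\iota u)')'=F_2-F_1(\pa_\zeta)'-\iota F_1(\pa_\theta)'.
\]
This is a regular and positive Dirichlet problem on $[0,\psi_e]$.
\end{proof}

\begin{lemma}\label{lem:rec}
Let $s\ge2$.
\begin{enumerate}
\item If $U\in\cH^{s+1}$ satisfies \eqref{eq:constraint} and $\Pi U\in\cV^{s+1}$, then $U=U(\xi)$ with $\xi^\zeta=0$ and $\norm\xi_s\lesssim\norm U_{s+1}$.
\item If $W\in\cW^{s+1}$, then $W=\sW(\phi,\mu,\omega)+(0,\delta\mu)$ with $\norm{(\phi,\mu,\omega)}_s\lesssim\norm W_{s+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We give formulas on each mode, from which the bounds are immediate. On the zero mode, we take $\xi=(\mathsf Hv^\zeta)x$ and $\omega=w$, where $W=(w,q)$. For $\bk\neq0$, let $T_\bk=m\pa_\theta+n\pa_\zeta$ and
\[
 \alpha=\frac1{i|\bk|^2}\Bigl(i_{T_\bk}i_v\vol+d\bigl((m-\iota n)u\bigr)\Bigr).
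\]
Cartan's formula gives $d\alpha=i_v\vol$. Using $x\cdot v=-i(m\iota+n)u$, we find $\alpha(\pa_\theta)=u$ and $\alpha(\pa_\zeta)=-\iota u$. Thus, $\xi=(\alpha_2,-\alpha_1,0)$ satisfies $x\cdot\xi=u$ and $i_\xi\beta=\alpha$, which proves (1). For (2), we have $\phi=w(T_\bk)/(i|\bk|^2)$ and
\begin{equation}\label{eq:mu}
 m\mu=i\rot w,\qquad \bar\kappa\mu=q.
\end{equation}
We use the first identity if $m\ne0$ and the second if $m=0$.
\end{proof}

\section{Uniform estimates for the inverse}\label{sec:inverse}

The main step is to show that derivatives in $x$ nearly preserve the orthogonality in Lemma~\ref{lem:split}.

\begin{lemma}\label{lem:key}
Let $s\ge1$ and $\vartheta=c_0^2/10$. Suppose that $l$ is large in terms of $s$ and $c_0$, or that $\iota$ is constant. There is $C$ such that, for all $\bk$, all $U\in\cV_\bk$ and all $W\in\cW_\bk$,
\[
 |\jap{D^sU,D^sW}|\le\vartheta\,|U|_\lambda|W|_\lambda,\qquad \lambda=\Lambda^C\jap\bk^\nu.
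\]
\end{lemma}

\begin{proof}
We call a term \emph{negligible} if it is $\lesssim\jap\bk^\nu\lambda^{-1}|U|_\lambda|W|_\lambda$ for all $\lambda\ge\Lambda\jap\bk^\nu$. The final choice of $C$ makes such terms as small as we wish. By \eqref{eq:interp}, the products $[U]_{s-1}[W]_s$ and $[U]_s[W]_{s-1}$ are negligible.

\smallskip\noindent\textit{The zero mode.}
Here $v=v^\zeta Z+\iota'u\,\pa_\theta$, $Du=v^\zeta x$ and $D(w(Z))=(q+\iota'I)x$. Therefore,
\[
 \norm{D^su}+\norm{D^sv-(D^sv^\zeta)Z}\lesssim[U]_{s-1},\qquad
 \norm{(D^sw)(Z)}\lesssim[W]_{s-1},
\]
and the whole inner product is negligible.

\smallskip\noindent\textit{An identity for the other modes.}
Let $\pa^\alpha=\pa_i\pa^{\alpha'}$ be a derivative of order $s$ in $x$, let $\mathbf n=x/\eps$, and put
\[
 R=x\cdot\pa^\alpha v+\kappa\pa^\alpha u=-[\pa^\alpha,x]\cdot v-[\pa^\alpha,\kappa]u.
\]
Using $\diver\pa^\alpha v=0$ and integrating $\int R\,\pa^\alpha\bar\mu$ by parts once, we obtain
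\begin{equation}\label{eq:identity}
\begin{aligned}
 \jap{\pa^\alpha U,\pa^\alpha W}
 ={}&\int_Q\bigl(\pa^\alpha v\cdot[\pa^\alpha,x]\bar\mu
 +\pa^\alpha u\,[\pa^\alpha,\kappa]\bar\mu-\pa_iR\,\pa^{\alpha'}\bar\mu\bigr)\\
 &+\int_{\pa Q}\bigl((\mathbf n\cdot\pa^\alpha v)\,\pa^\alpha\bar\phi
 +\mathbf n_iR\,\pa^{\alpha'}\bar\mu\bigr).
\end{aligned}
\end{equation}

\smallskip\noindent\textit{The interior terms.}
We have $D\kappa=imD\iota$, and \eqref{eq:mu} gives $|m|\norm{D^j\mu}\le2\norm{D^{j+1}W}$. Terms in which two or more derivatives fall on $\kappa$ are therefore negligible. The rest of the first integral is at most
\[
 C_s\norm{D\iota}_{L^\infty}\norm{D^sU}\norm{D^sW}+C_s\norm{D^sU}\norm{D^{s-1}\mu},
\]
where $C_s$ depends only on $s$. The first term is small by (H3). The second is at most $2C_s|m|^{-1}|U|_\lambda|W|_\lambda$, which is small if $|m|>m_0(s,c_0)$. If $|m|\le m_0$, then $|\kappa|^{-1}\lesssim1$ on $Q$ by (H3). In that case, $\mu=q/\bar\kappa$ satisfies $[\mu]_{s-1}\lesssim[W]_{s-1}$, and the second term is negligible.

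\smallskip\noindent\textit{The boundary terms.}
The field $\tilde v=\pa^{\alpha'}v$ is solenoidal, so $\mathbf n\cdot\pa_i\tilde v$ is a combination of tangential derivatives of its components. These components have angular frequencies at most $|\bk|+s$. Thus, in the norm of $L^2(\pa Q)$, \eqref{eq:interp} gives
\[
 \norm{\mathbf n\cdot\pa^\alpha v}_{\pa Q}+\norm R_{\pa Q}
 \lesssim\jap\bk\sum_{j<s}\norm{D^jU}_{\pa Q}\lesssim\jap\bk\lambda^{-1/2}|U|_\lambda.
\]
On $\pa Q$, the Diophantine condition gives $|D^j(1/\kappa)|\lesssim\jap\bk^{\nu(j+1)-1}$. Since $\mu=q/\bar\kappa$ and $\nabla\phi=w-\mu x$, we obtain
\[
 \norm{\pa^\alpha\phi}_{\pa Q}+\norm{\pa^{\alpha'}\mu}_{\pa Q}
 \lesssim\sum_{j<s}\jap\bk^{\nu(s-j)-1}\norm{D^jW}_{\pa Q}
 \lesssim\jap\bk^{\nu-1}\lambda^{-1/2}|W|_\lambda.
\]
The second integral in \eqref{eq:identity} is therefore negligible.
\end{proof}

\begin{proposition}[The uniform inverse]\label{prop:inverse}
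Let $s_*\ge3$ and let $l$ be large. Suppose that $\cA$ is smooth, $\norm\cA_4\lesssim1$, and
\begin{equation}\label{eq:coercive}
 \eps|\sigma|+c_0\le\cA\le c_0^{-1}.
\end{equation}
For every smooth $F$, there are $\xi$ and $(\phi,\mu,\omega)$ such that $\xi^\zeta=0$, $x\cdot\xi=0$ on $\pa Q$, and
\begin{gather*}
 \cL U(\xi)-\sW(\phi,\mu,\omega)=F,\\
 \norm{(\xi,\phi,\mu,\omega)}_{s-1}\lesssim\norm F_s+\norm\cA_s\norm F_3,\qquad 3\le s\le s_*.
\end{gather*}
If $\iota$ is constant, the estimate holds for every $s\ge3$.
\end{proposition}

\begin{proof}
We first show that all $U\in\cV^s$ and $W\in\cW^s$ satisfy
\begin{equation}\label{eq:apriori}
 \norm U_s+\norm W_s\lesssim\norm F_s+\norm\cA_s\norm F_3,\qquad F:=\cL U-W.
\end{equation}
By density, we may take finite sums of smooth modes. Pairing with $U$ gives $c_0\norm U\le\norm F$, and hence $\norm W\lesssim\norm F$. We put $\mathcal E=\norm F_s+\norm\cA_s\norm U_{L^\infty}$.

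The Lie derivatives $T=L_{\pa_\theta},L_{\pa_\zeta}$ preserve both spaces and commute with $\pot$. We apply the $L^2$ estimate to $T^{\nu s}U$ and $T^{\nu s}W$, use Moser's commutator inequality
\[
 \norm{[T^{\nu s},\cA]U}\lesssim\norm{T\cA}_{L^\infty}\norm{\jap T^{\nu s-1}U}+\norm\cA_s\norm U_{L^\infty},
\]
and absorb the first term by interpolation. This gives $\norm{\jap T^{\nu s}(U,W)}\lesssim\mathcal E$.

The commutator inequality on the disks, the smoothing property of $\pot$ and \eqref{eq:interp} give
\[
 \norm{\cA D^sU-D^sW}\le\Lambda^C([U]_{s-1}+\mathcal E)\le\vartheta\norm{D^sU}+\Lambda^{C'}\mathcal E.
\]
In particular, $\norm{D^sW}\le2c_0^{-1}\norm{D^sU}+\Lambda^C\mathcal E$. Summing Lemma~\ref{lem:key} over the modes yields
\[
 |\jap{D^sU,D^sW}|\le2\vartheta\bigl(\norm{D^sU}+\Lambda^C\mathcal E\bigr)\bigl(\norm{D^sW}+\Lambda^C\mathcal E\bigr).
\]
We conclude that
\[
 c_0\norm{D^sU}^2\le\jap{\cA D^sU,D^sU}
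 \le\Bigl(\frac{4\vartheta}{c_0}+\vartheta\Bigr)\norm{D^sU}^2+\Lambda^C\mathcal E\bigl(\norm{D^sU}+\mathcal E\bigr).
\]
The first coefficient on the right is at most $c_0/2$, so $\norm U_s+\norm W_s\lesssim\mathcal E$. For $s=3$, the inequality $\norm U_{L^\infty}\lesssim\norm U_3^{2/3}\norm U^{1/3}$ then gives $\norm U_{L^\infty}\lesssim\norm F_3$. This proves \eqref{eq:apriori}.

The same estimate holds uniformly for $\cL_t=(1-t)\mathrm{Id}+t\cL$, $0\le t\le1$. The map $(U,W)\mapsto\cL_tU-W$ from $\cV^s\times\cW^s$ to $\cH^s$ has dense range at $t=0$, by Lemma~\ref{lem:split}. By the method of continuity, it is an isomorphism at $t=1$. The solution is unique in $L^2$, so it does not depend on $s$. We now take a weak limit of $U$ and of the potentials in Lemma~\ref{lem:rec}(2) along a sequence $\delta\to0$. The limit $U$ satisfies \eqref{eq:constraint} and $u|_{\pa Q}=0$, and Lemma~\ref{lem:rec}(1) provides $\xi$. For real $F$, we take real parts.
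\end{proof}

\section{From approximate to exact solutions}\label{sec:NM}

\begin{theorem}\label{thm:NM}
There is $l=l(r,\tau,c_0)$ with the following property. If \textup{(H1)--(H3)} hold and $\norm{\cF(Y^0)}_0\le\Lambda^{-l}$, then $\cF$ has a stable zero $Y$ with $\norm{Y-Y^0}_{C^{r+1}}\le\Lambda^{-1}$. If $\iota$ is constant, $Y$ is smooth.
\end{theorem}

We use the iteration of Moser \cite{Moser} with an inverse that is exact up to a quadratic error, as in \cite{Zehnder,Hamilton}. We include the argument because we need its dependence on $\Lambda$.

\subsection{The Newton step}

Below, $d$ is a sufficiently large absolute integer. We call a smooth $Y$ \emph{admissible} if $\norm{Y-Y^0}_{2d}\le\Lambda^{-C_0}$. We fix $C_0$ so that admissible $Y$ satisfy \eqref{eq:coercive}, as well as the lower bounds in (H1) up to a factor of two. By \eqref{eq:moser}, \eqref{eq:hardy} and Taylor's formula, admissible $Y$ and $Y+\dot Y$ satisfy
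\begin{equation}\label{eq:F}
\begin{gathered}
 \norm{\cF(Y)}_s+\norm\cA_s+|\sigma|\lesssim1+\norm Y_{s+d},\qquad
 \norm{\cF'(Y)\dot Y}_0\lesssim\norm{\dot Y}_d,\\
 \norm{\cF(Y+\dot Y)-\cF(Y)-\cF'(Y)\dot Y}_0\lesssim\norm{\dot Y}_d^2.
\end{gathered}
\end{equation}
We fix a multiple $S$ of four with $S\ge40d$ and $S\ge4r+16$.

\begin{lemma}\label{lem:step}
For each admissible $Y$, there is $\dot Y$ such that, with $\cF=\cF(Y)$,
\[
 \norm{\dot Y}_s\lesssim\norm\cF_{s+d}+\norm Y_{s+d}\norm\cF_d\quad(s\le S),\qquad
 \norm{\cF+\cF'(Y)\dot Y}_0\lesssim\norm\cF_d^2.
\]
If $\iota$ is constant, the first estimate holds for all $s$.
\end{lemma}

\begin{proof}
We put $u_\pa=-\cF_\pa/\pa_\psi(\varrho\circ X)$ on $\pa Q$ and $\xi_0=\chi(|x|/\eps)\,u_\pa\,\pa_\psi$, where $\chi$ vanishes near $0$ and $\chi(1)=1$. Proposition~\ref{prop:inverse}, with $s_*=S+d$, gives a solution of
\[
 \cL U(\xi_1)-\sW(\phi_1,\mu_1,\omega_1)=(\cF_1,\cF_2)-\cL U(\xi_0).
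\]
Let $\xi=\xi_0+\xi_1$ and $U(\xi)=(v,u)$. We write the closed form $i_\xi\beta-\pot v$ as $d\phi_*+c\,d\zeta$, with $c$ constant and $\phi_*$ of mean zero. With $w$ as in Lemma~\ref{lem:lin}, we set
\[
 \dot Y=\bigl((\nabla X)\xi,\ w(\xi)+\sigma\phi_*-\phi_1,\ -\eta(\xi)-\mu_1,\ \sigma c\,d\zeta-\omega_1\bigr).
\]
That lemma gives
\[
 \cF+\cF'(Y)\dot Y=\bigl(L_\xi\cF_1,\ \diver(\cF_2\xi),\ \xi^\theta\pa_\theta\cF_\pa\bigr).
\]
Both estimates follow from Proposition~\ref{prop:inverse}, \eqref{eq:moser} and the Poincar\'e inequality for $\phi_*$. Each operation loses a fixed number of derivatives, and $d$ is chosen to exceed their total.
\end{proof}

\subsection{Existence and smoothness}

\begin{proof}[Proof of Theorem~\ref{thm:NM}]
Let $\lambda_0=\Lambda^{C_1}$, $\lambda_{n+1}=\lambda_n^{3/2}$ and $Y^{n+1}=Y^n+\sS_{\lambda_n}\dot Y^n$, with $\dot Y^n$ from Lemma~\ref{lem:step}. We claim that, for $C_1$ large, every $Y^n$ is admissible and
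\begin{equation}\label{eq:induction}
 1+\norm{Y^n}_S\le\lambda_n^{5d},\qquad \norm{\cF(Y^n)}_0\le\lambda_n^{-S/2}.
\end{equation}
For $n=0$, this holds once $l\ge C_1S/2$. Assume it up to $n$, and write $\lambda=\lambda_n$. By \eqref{eq:F}, $\norm{\cF(Y^n)}_{S-d}\lesssim\lambda^{5d}$, so convexity gives $\norm{\cF(Y^n)}_{2d}\lesssim\lambda^{2d-S/2}$. Hence,
\[
 \norm{\dot Y^n}_d\lesssim\lambda^{2d-S/2},\qquad
 \norm{\dot Y^n}_{S-2d}\lesssim\lambda^{5d},\qquad
 \norm{\sS_\lambda\dot Y^n}_S\lesssim\lambda^{7d}.
\]
Convexity now gives $\norm{Y^{n+1}-Y^n}_{S/4}\lesssim\lambda^{13d/4-3S/8}\le\lambda^{-1}$. Summing these increments shows that $Y^{n+1}$ is admissible. By \eqref{eq:F}, \eqref{eq:smooth} and Lemma~\ref{lem:step},
\[
 \norm{\cF(Y^{n+1})}_0\lesssim\lambda^{4d-S}+\norm{(1-\sS_\lambda)\dot Y^n}_d\lesssim\lambda^{8d-S}.
\]
Since $7d<\frac{15}2d$ and $8d-S<-\frac34S$, a large $C_1$ absorbs the constants, and \eqref{eq:induction} holds for $n+1$. Thus, $Y^n$ converges in $\cH^{S/4}\subset C^{r+1}$ to a zero $Y$, which satisfies \eqref{eq:coercive} and $\norm{Y-Y^0}_{C^{r+1}}\lesssim\lambda_0^{-1}$.

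If $\iota$ is constant, then $1+\norm{Y^{n+1}}_s\le C_s\lambda_n^{2d}(1+\norm{Y^n}_s)$ for every $s\ge S$. This implies $\norm{Y^n}_s\le C_s'\lambda_n^{5d}$. The same convexity argument then gives convergence in $\cH^{s/4}$ for every multiple $s$ of four.
\end{proof}

\subsection{Parameters and symmetry}\label{ss:param}

We record three complements to Theorem~\ref{thm:NM}.

(a) Suppose that $\varrho$ depends on $t\in\T$, with $C^l$ norms taken jointly. We then work on $Q\times\T$ and include the frequency in $t$ in the operator $\jap T$. The constraints do not involve $t$, so Lemmas~\ref{lem:split}, \ref{lem:rec} and~\ref{lem:key} apply to each Fourier mode in $t$. In Proposition~\ref{prop:inverse}, $\pa_t$ is a third choice of $T$, and $\sigma(t)$ is a coefficient whose commutators are estimated like those of $\cA$. The Sobolev inequalities that we used are valid in dimension four. The solution therefore has the stated regularity jointly in $t$.

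(b) Suppose in addition that $\cF(Y^0)=0$ at $t=0$. If $\cF(Y^n)$ vanishes at $t=0$, then so does $\dot Y^n$, by the $L^2$ estimate at fixed $t$. We replace $\sS_\lambda\dot Y^n$ by $\sS_\lambda\dot Y^n-(\sS_\lambda\dot Y^n)|_{t=0}$. By the trace theorem, this costs one derivative in \eqref{eq:smooth}, which we absorb by increasing $d$. The solution then equals $Y^0$ at $t=0$.

(c) Suppose that $\varrho$ is invariant under a rotation $\mathsf R$, that $X^0(x,\zeta+2\pi/N)=\mathsf RX^0(x,\zeta)$, and that $\phi^0,\mu^0$ have period $2\pi/N$ in $\zeta$. Then $\cA$ and $\cF$ have this period, and so does the unique solution of the regularized linear problem. All other steps commute with translations in $\zeta$. Hence, the iterates and their limit have the same symmetry.

\section{Solutions in thin tubes}\label{sec:tubes}

We now construct $Y^0$. Formal expansions about an axis are classical \cite{Mercier,GB,SRJLB}. We need a version in which the boundary and both profiles are prescribed.

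\subsection{The asymptotic expansion}

We fix $a\in\{1,2\}$ and set $E(\zeta)x=ax^1e_1+a^{-1}x^2e_2$. We take a shape function with
\[
 \rho(\gamma+Ex)=\psi+\rho_3(x,\zeta)\quad\text{for small }x,
\]
where $\rho_3$ is a cubic form in $x$. Round tubes correspond to $a=1$ and $\rho_3=0$. We look for $w=\mu\,d\psi+I\,d\theta+(G+\Gamma)\,d\zeta$, where $I$ and $G$ depend on $(\psi,\eps)$ and vanish at $\psi=0$, and $\Gamma$ depends on $(\zeta,\eps)$. This has the form \eqref{eq:W}, since $\Gamma d\zeta=d\phi+(\Pi\Gamma)d\zeta$. Evaluating $\cF_1$ on the frame $\pa_1,\pa_2,Z$, we see that $\cF=0$, with $\varrho=\rho-\psi_e$, is the system
\begin{align}
 ZX\cdot d_xX&=J(\mu\,d\psi+I\,d\theta),\label{eq:A}\\
 |ZX|^2&=J(\Gamma+G+\iota I),\label{eq:B}\\
 Z\mu-G'-\iota I'&=p'J,\label{eq:C}\\
 \rho(X)&=\psi_e\quad\text{on }|x|=\eps.\label{eq:Dbd}
\end{align}

Let $\cP_n$ be the space of polynomials in $x$ and $\eps^2$, homogeneous of degree $n$ in $(x,\eps)$, with coefficients in $C^\infty(\T)$. A subscript $n$ denotes the component in $\cP_n$. Setting $\eps=1$ identifies $\cP_n$ with the polynomials in $x$ of degree at most $n$ and of the parity of $n$. We put $\iota_0=\iota(0)$ and $Z_0=\pa_\zeta+\iota_0\pa_\theta$. Only the modes with $|m|\le n$ occur in $\cP_n$ and $\iota_0$ is irrational, so $Z_0$ is invertible on $\cP_n\cap\ker\Pi$.

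\begin{lemma}\label{lem:formal}
The system \eqref{eq:A}--\eqref{eq:Dbd} has a formal solution with
\[
 X=\gamma+Ex+\sum_{n\ge2}(Ey_n+z_n\gamma_\zeta),\qquad y_n\in\cP_n^2,\quad z_n\in\cP_n.
\]
\end{lemma}

\begin{proof}
We define a matrix $\Sigma(\zeta)$ by $\Sigma x=E^TZ_0(Ex)$. With $x^\perp=(-x^2,x^1)$, we have $(\Sigma-\Sigma^T)x=\sigma_0x^\perp$ for the constant $\sigma_0=2\mathsf t+\iota_0(a^2+a^{-2})$. The choices
\[
 \Gamma_0=1,\quad\mu_0=0,\quad I_2=\sigma_0\psi,\quad
 G_2=-(p'(0)+\iota_0\sigma_0)\psi,\quad z_2=-\tfrac12x\cdot\Sigma x
\]
solve \eqref{eq:A} through degree one, \eqref{eq:B} and \eqref{eq:C} in degree zero, and \eqref{eq:Dbd} through degree two. At step $n\ge2$, we determine $y_n$, $\Gamma_{n-1}$, $\mu_{n-1}$, $G_{n+1}$, $I_{n+1}$ and $z_{n+1}$. We set $\eps=1$ and write $*$ for polynomials that are already known.

Equation \eqref{eq:B} in degree $n-1$ and \eqref{eq:Dbd} in degree $n+1$ read
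\[
 D\cdot y_n+\Gamma_{n-1}=*,\qquad x\cdot y_n=*\quad\text{on }|x|=1.
\]
We choose $\Gamma_{n-1}(\zeta)$ so that the divergence theorem holds; for even $n$, parity gives $\Gamma_{n-1}=0$. We solve the first equation in $\cP_n^2$ and correct the boundary values by the gradient of a harmonic polynomial. We remain free to add $D^\perp h$ to $y_n$, where $h\in\cP_{n+1}$ vanishes on the unit circle.

Equation \eqref{eq:C} in degree $n-1$ reads $Z_0\mu_{n-1}-G_{n+1}'-\iota_0I_{n+1}'=*$. It determines $\mu_{n-1}\in\ker\Pi$ and $G_{n+1}+\iota_0I_{n+1}$, independently of $h$.

In \eqref{eq:A} in degree $n$, the term $z_{n+1}$ contributes $d_xz_{n+1}$. It therefore suffices to solve the equation obtained by applying $\rot$. The contribution of $y=y_n$ to the left-hand side is
\[
 Z_0(Ex)\cdot E\,d_xy+Z_0(Ey)\cdot E\,dx
 =d_x(\Sigma x\cdot y)+\bigl(\sigma_0y^\perp+E^TE[Z_0,y]\bigr)\cdot dx,
\]
where $[Z_0,y]$ is the Lie bracket. We thus need
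\begin{equation}\label{eq:rot}
 \sigma_0D\cdot y_n+\rot(E^TE[Z_0,y_n])
 =I_{n+1}'-\pa_\theta\mu_{n-1}+\sigma_0\rot(J_{n-1}\psi\,d\theta)+*.
\end{equation}
Here $J_{n-1}$ does not depend on $h$, and $[Z_0,D^\perp h]=D^\perp Z_0h$. Hence, \eqref{eq:rot} reads
\[
 \Delta_aZ_0h=I_{n+1}'+*,\qquad \Delta_a=a^{-2}\pa_1^2+a^2\pa_2^2.
\]
For fixed $\zeta$, the map $g\mapsto\Delta_a((1-|x|^2)g)$ is an injective endomorphism of a finite-dimensional space. The Dirichlet inverse $\Delta_a^{-1}$ therefore maps $\cP_{n-1}$ onto $(1-|x|^2)\cP_{n-1}$. On the invariant elements of $\cP_{n-1}$, the endomorphism $g\mapsto(1-|x|^2)^{-1}\Pi\Delta_a^{-1}g$ is injective, because $\int g\,\Delta_a^{-1}g<0$ for $g\neq0$, and so it is bijective. We can thus choose $I_{n+1}$ so that $H=\Delta_a^{-1}(I_{n+1}'+*)$ satisfies $\Pi H=0$. Then $h=Z_0^{-1}H$ vanishes on the unit circle, and the step is complete.
\end{proof}

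By Borel's lemma, we can realize $X$, $\mu$, $\Gamma$, $I/\psi$ and $G/\psi$ as smooth functions of their respective variables. We obtain $Y^0$, smooth in $(x,\zeta,\eps)$, whose residual on $Q_\eps$ is $O(\eps^j)$ for every $j$.

\subsection{The magnetic well}

We compute $\cA$ at $x=0$, $\eps=0$. Let $\ell=\gamma_{\zeta\zeta}\cdot Ex$, which is not identically zero because $\gamma$ is closed. From \eqref{eq:B} and \eqref{eq:C} in degree one, and from the expansion of the determinant, we have
\begin{equation}\label{eq:first}
 J_1=-2\ell=D\cdot y_2-\ell,\qquad \mu_1=-2p'(0)Z_0^{-1}\ell.
\end{equation}
We average \eqref{eq:C} and differentiate in $\psi$. At $x=0$, $\eps=0$, this gives the last of the identities
\[
 M=\operatorname{diag}(a^2,a^{-2},1),\qquad
 \eta=-d_x\mu_1-p'(0)\,d\zeta,\qquad K=p'(0)\,(\Pi J)'.
\]
The quantity $-(\Pi J)'$ is the depth of the \emph{magnetic well}. At $\eps=0$, \eqref{eq:B} in degree two reads $J_2=p'(0)\psi+|Z_0(Ex)|^2+2\gamma_\zeta\cdot Z_0X_2$. We average, integrate by parts in $\zeta$, and use that the mean of a quadratic form $g$ over a circle is $\frac12\psi\Delta g$. The result is
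\begin{equation}\label{eq:well}
 (\Pi J)'=p'(0)+\psi^{-1}\Pi|Z_0(Ex)|^2-\Pi(D\ell\cdot\Delta y_2).
\end{equation}

\begin{lemma}\label{lem:well}
The matrix $\cA$ is positive definite at $x=0$, $\eps=0$ in each of the following cases.
\begin{enumerate}
\item $a=1$, $\rho_3=0$, $p'(0)\cD(\iota_0)>0$, and $|p'(0)|$ is small.
\item $a=2$, $p'(0)\neq0$ is arbitrary, and $\rho_3$ is suitably chosen.
\end{enumerate}
\end{lemma}

\begin{proof}
We need $K>\eta\cdot M^{-1}\eta$ for all $\zeta$. In case (1), we have $\sigma_0=2(\iota_0+\mathsf t)$, $z_2=0$ and $Z_0(Ex)=\frac12\sigma_0Ex^\perp-\ell\gamma_\zeta$. Hence,
\[
 \psi^{-1}\Pi|Z_0(Ex)|^2=\tfrac12\sigma_0^2+\sum_n|g_n|^2.
\]
For $n=2$, the terms $I_3'$ and $*$ in \eqref{eq:rot} vanish, and $\rot(\ell\psi\,d\theta)=\frac32\ell$. With \eqref{eq:first}, we obtain
\[
 D\cdot y_2=-\ell,\qquad Z_0\rot y_2=-2\sigma_0\ell-\pa_\theta\mu_1.
\]
Since $\ell=\operatorname{Re}\sum_ng_ne^{in\zeta}(x^1+ix^2)$, we have
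\[
 \Pi|D\ell|^2=\sum_n|g_n|^2,\qquad
 \Pi(D\ell\cdot D^\perp Z_0^{-1}\ell)=-\sum_n\frac{|g_n|^2}{\iota_0+n}.
\]
Inserting $\Delta y_2=D(D\cdot y_2)+D^\perp\rot y_2$ in \eqref{eq:well} gives $K=2p'(0)\cD(\iota_0)+O(p'(0)^2)$. Since $|\eta|^2=O(p'(0)^2)$, the claim follows.

In case (2), we start from the second step of Lemma~\ref{lem:formal} with $\rho_3=0$. Let $\ell_*$ be the linear form with $D^\perp\ell_*=D\ell$. The second derivatives $\pa_1^2H$ and $\pa_2^2H$ of a cubic form $H$ are arbitrary linear forms. As $a\ne1$, there is such an $H$ with $\Delta_aH=0$ and $\Delta H=Z_0\ell_*$. The cubic form $h=Z_0^{-1}H$ satisfies $\Delta_aZ_0h=0$ and $\Delta D^\perp h=D\ell$. For any $b\in\R$, the field $y_2+bD^\perp h$ therefore solves the second step for $\rho_3=b\,\pa_\theta h$, and we continue the expansion from it. This leaves $M$ and $\eta$ unchanged at $x=0$, $\eps=0$, and it lowers \eqref{eq:well} by $b\,\Pi|D\ell|^2$. Thus, $K$ can be made arbitrarily large.
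\end{proof}

For a circle with its standard frame, $\cD(\iota_0)=\iota_0^2-1$. Case (1) with $p'<0$ then reduces to the familiar condition that the safety factor of a tokamak exceed one.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose $\rho$ by Lemma~\ref{lem:well}. By continuity, (H2) holds on $Q_\eps$ for all small $\eps$, with one constant $c_0$. Let $l_0=l(r,\tau,c_0)$ be given by Theorem~\ref{thm:NM}, and put $\Lambda=\eps^{-\tau}$, $l=\tau l_0+1$ and $\varrho=\rho-\psi_e-f$.

We check the other hypotheses, with $l_0$ in place of $l$, for small $\eps$. The $C^{l_0}$ norms are bounded, and both $J$ and $\pa_\psi(\varrho\circ X^0)|_{\pa Q}$ equal $1+O(\eps)$. This gives (H1). Condition (H3) follows from $|D\iota|=O(\eps)$, the irrationality of $\iota_0$, and \eqref{eq:dio}. Finally, $\norm{\cF(Y^0)}_0=O(\eps^l)\le\Lambda^{-l_0}$. We obtain a stable zero $Y$ of $\cF$, which is smooth if $\iota$ is constant.

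In the tubular coordinates $(x,\zeta)\mapsto\gamma+Ex$, the map $X$ differs from the identity by $O(\eps^2)$ in $C^0$ and by $O(\eps)$ in $C^1$. Its lift to the convex cover of $Q$ is therefore injective, and $X$ is an embedding. The closed surface $X(\pa Q)$ lies in the torus $\{\varrho=0\}$, so it equals this torus, and $X(Q)=\Omega$. This proves (1), (2) and the first assertion of (3). Part (4) follows from Section~\ref{ss:param}(a).

If $g_n\neq0$ for some $n\ne\mathsf t$, then $\cD$ has a simple pole at $-n$ and is negative on one side of it. Otherwise, $\cD(\iota_0)=(\iota_0+\mathsf t)^2-\sum_n|g_n|^2$, which is negative near $-\mathsf t$. This completes (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tubes}]
We take for $\iota$ a Diophantine constant with $\cD(\iota)<0$, and $p=-c\psi$ with $c>0$ small. The first assertion follows from Theorem~\ref{thm:main}, since the field lines are the images of the orbits of $Z$.

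For the second, let $\gamma$ be a dilate of the curve $(\cos s,\sin s,h(Ns))$. Here, $h\ge0$ is a small function on $\T$, supported in a short interval and not even about any point. An isometry of $\gamma$ preserves the circle on which most of $\gamma$ lies, as well as the upper half-space. The isometry group of $\gamma$ is therefore $C_N$. We choose an equivariant frame. The expansion and its Borel sum can then be taken with period $2\pi/N$ in that frame.

We apply Theorem~\ref{thm:main}(4) and Section~\ref{ss:param}(c) with $f=\eps^{l+1}\sin t$, and we restrict to $|t|\le1$. This gives $C_N$-invariant equilibria on round tubes of distinct radii around $\gamma$. A thin round tube determines its core. These domains are thus pairwise nonsimilar and have no isometries outside $C_N$.
\end{proof}

\section{Persistence and its obstructions}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp}. For (1), we let $Y^0$ be the given solution and $\varrho$ a defining function of $\Omega$ with unit gradient on $\pa\Omega$. Conditions (H1)--(H3) hold for suitable $c_0,\tau$ and large $\Lambda$. Given $f\in C_c^\infty(\R^3)$, we apply Section~\ref{ss:param}(a) and (b) to $\varrho-cf\sin t$ with $c>0$ small, and we rescale $t$.

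\subsection{The energy of a response}

Suppose that $X$ persists in $C^2$. Differentiating \eqref{eq:N} along the families and using Lemma~\ref{lem:lin}, we obtain, for each $f\in C^\infty(\pa Q)$, a field $\xi\in C^2$ such that $u|_{\pa Q}=f$ and $\cL U(\xi)$ solves \eqref{eq:N}. We call $U_f=U(\xi)$ a \emph{response} to $f$, and we allow complex $f$ by linearity.

If $(w,q)$ solves \eqref{eq:N} and $\tilde\xi$ is tangent to $\pa Q$, then $i_{\tilde\xi}\beta$ pulls back to zero on $\pa Q$. Stokes' theorem gives
\[
 \int w\wedge d(i_{\tilde\xi}\beta)=\int dw(Z,\tilde\xi)\,\vol=-\int q\,(x\cdot\tilde\xi)\,\vol,
\]
so $(w,q)$ is orthogonal to $U(\tilde\xi)$. The coercivity of $\cL$ then implies
\begin{equation}\label{eq:min}
 \norm{U_f}\le C\norm{U(\hat\xi)}\quad\text{whenever }x\cdot\hat\xi=f\text{ on }\pa Q.
\end{equation}
In particular, $U_f$ is unique, and $f\mapsto U_f$ is linear and continuous into $L^2$. We take $f=e^{i(m\theta+n\zeta)}$ with $|n|\le Cm$. If all responses are of class $C^N$, the closed graph theorem gives an exponent $N_1$ such that
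\begin{equation}\label{eq:closed}
 \norm{U_f}_{C^N}\le Cm^{N_1}.
\end{equation}

Suppose that $\delta>0$ is small, $|\iota(\psi_e)+n/m|\le C\delta$ and $m\delta\le C$. Let $\chi$ be a cutoff supported in $[-1,1]$ with $\chi(0)=1$, and put
\[
 \hat u=\chi\Bigl(\frac{\psi_e-\psi}\delta\Bigr)f,\qquad
 \hat\xi=\hat u\,\pa_\psi+\frac im(\pa_\psi\hat u)\,\pa_\theta.
\]
The components of the corresponding $\hat v$ along $\pa_\psi,\pa_\theta,\pa_\zeta$ are $-i(m\iota+n)\hat u$, $\iota'\hat u+(\iota+n/m)\pa_\psi\hat u$ and $0$. They are bounded, so \eqref{eq:min} gives
\begin{equation}\label{eq:energy}
 \norm{U_f}^2\le C\delta.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Since $|u|=1$ on $\pa Q$, \eqref{eq:closed} with $N=1$ gives $\norm{U_f}^2\ge cm^{-N_1}$. If $\iota(\psi_e)$ is rational or Liouville, then \eqref{eq:energy} applies with $\delta=m^{-N_1-1}$ for arbitrarily large $m$. This is a contradiction.
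\end{proof}

\subsection{Shear at the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(3)]
Suppose that all responses are smooth and that $\iota'(\psi_e)\ne0$. By (2), $\iota(\psi_e)$ is Diophantine with some exponent $\tau\ge2$.

\smallskip\noindent\textit{A radial system.}
We work in a collar of $\pa Q$, in the coordinates $(\psi,\theta,\zeta)$. By the last assertion of Lemma~\ref{lem:lin}, $(w,q)=\cA_0U_f$ solves \eqref{eq:N}, where $\cA_0$ is the matrix $\cA$ formed with $\sigma=0$. The angular block of $M$ is invertible. All components of $(v,u,w,q)$ are therefore given by $\mathsf B\ba$, where $\ba=(u,v^\psi,w_\theta,w_\zeta)$ and $\mathsf B$ is a fixed smooth matrix function. On a Fourier mode $\bj=(j_1,j_2)\ne0$, with $\varkappa_\bj=j_1\iota+j_2$, equations \eqref{eq:constraint} and \eqref{eq:N} give
\begin{gather*}
 \varkappa_\bj\pa_\psi u=j_1v^\theta+j_2v^\zeta-j_1\iota'u,\qquad
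 \pa_\psi v^\psi=-i(j_1v^\theta+j_2v^\zeta),\\
 \varkappa_\bj\pa_\psi(w_\theta,w_\zeta)=(i\varkappa_\bj w_\psi+q)\,\bj.
\end{gather*}
We abbreviate this as
\begin{equation}\label{eq:radial}
 \varkappa_\bj\pa_\psi\ba_\bj=\mathsf E_\bj(\mathsf B\ba)_\bj,
\end{equation}
where the entries of $\mathsf E_\bj$ are constant multiples of $j_1\iota'$ and of the entries of $\bj$ and $\varkappa_\bj\bj$.

\smallskip\noindent\textit{Rescaling.}
The convergents of the continued fraction of $\iota(\psi_e)$ approach it from both sides. There is thus a sequence $\bk=(m,n)$ with $m\to\infty$ such that $\varkappa_\bk$ vanishes at $\psi_e-\delta$, where $0<\delta\le Cm^{-2}$. We consider the responses to $e^{i(m\theta+n\zeta)}$ and set $\psi=\psi_e-\delta+\delta y$. We fix $R>1$ and take all norms in $y\in[-R,1]$. For large $m$, \eqref{eq:energy} gives
\begin{equation}\label{eq:L2}
 \norm{\ba_\bj}_{L^2}\le C\quad\text{for all }\bj,\qquad\text{with $C$ independent of $R$.}
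\end{equation}
The matrices $\delta y\,\mathsf E_\bk/\varkappa_\bk$ converge, with all their derivatives, to a constant matrix $\mathsf E_\infty$. We put $\mathsf C=\mathsf E_\infty(\Pi\mathsf B)(\psi_e)$, fix an integer $N>|\mathsf C|$, take $N_1$ from \eqref{eq:closed}, and fix $N_2>2\tau N_1$. We set
\[
 A=1+\sup_\bj\jap{\bj-\bk}^{-N_2}\norm{\ba_\bj}_{C^N}.
\]
Since the Fourier coefficients of $\mathsf B$ decay rapidly, $\norm{(\mathsf B\ba)_\bj}_{C^N}\le C\jap{\bj-\bk}^{N_2}A$.

\smallskip\noindent\textit{The nonresonant modes.}
If $0<|\bj-\bk|\le m^{1/(2\tau)}$, the Diophantine condition gives $|\varkappa_\bj|\ge cm^{-1/2}$, while the derivatives of $\varkappa_\bj$ in $y$ are $O(1/m)$. Hence, $\delta\mathsf E_\bj/\varkappa_\bj=O(m^{-1/2})$ in $C^N$. We use \eqref{eq:radial} for these modes and \eqref{eq:closed} for all other $\bj\neq\bk$, and we obtain
\begin{equation}\label{eq:nonres}
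 \sup_{\bj\ne\bk}\jap{\bj-\bk}^{-N_2}\norm{\pa_y\ba_\bj}_{C^{N-1}}=o(A).
\end{equation}

\smallskip\noindent\textit{The resonant mode.}
For $\bj=\bk$, \eqref{eq:radial} reads
\[
 y\pa_y\ba_\bk=\frac{\delta y\,\mathsf E_\bk}{\varkappa_\bk}\sum_\bj\mathsf B_{\bk-\bj}\,\ba_\bj.
\]
We differentiate $N$ times. A derivative on a coefficient gives a factor $o(1)$, and derivatives of the other modes are controlled by \eqref{eq:nonres}. Thus, $g=\pa_y^N\ba_\bk$ satisfies $y\pa_yg+(N-\mathsf C)g=h$ with $\norm h_{C^0}=o(A)$. Since $g$ is smooth at $y=0$,
\[
 g(y)=\int_0^1s^{N-1-\mathsf C}h(sy)\,ds,\qquad\text{so that}\quad\norm g_{C^0}=o(A).
\]
Together with \eqref{eq:L2} and \eqref{eq:nonres}, this gives $A\le C_R+o(A)$. Hence, $A$ is bounded and $\pa_y^N\ba_\bk\to0$ uniformly on $[-R,1]$. A diagonal subsequence of $\ba_\bk$ converges locally uniformly on $(-\infty,1]$ to a polynomial. By \eqref{eq:L2}, this polynomial is square integrable on the half-line, so it vanishes. This contradicts the boundary condition $u_\bk(1)=1$.
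\end{proof}

\end{document}
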